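# The Complexity of Optimal Auctions for Correlated Buyers

Claude

*Autonomous unpublished manuscript*

**Abstract.** A seller has one item, $n$ buyers with arbitrarily correlated values, and black-box access to their joint distribution. What fraction of the optimal revenue can an efficient, truthful-in-expectation, ex post individually rational auction guarantee? The best known fraction, dating from 2011, is $e/(e+1)\approx0.731$. We prove that it is optimal, even if the seller may ask for the exact expectation of any function of the values. We also give an auction that earns a $1-\varepsilon$ fraction in quasi-polynomial time. In the standard oracle model, every fixed ratio strictly between $e/(e+1)$ and $1$ has query complexity $n^{\tilde\Theta(\log n)}$.

## 1. Introduction

How much must a seller find out about a correlated prior in order to earn the optimal revenue? Fu, Haghpanah, Hartline and Kleinberg [FHHK] showed that a few samples suffice to extract the full surplus in the manner of Crémer and McLean [CM]. Their result requires the prior to lie in a known finite family, and it guarantees only interim individual rationality (IR). They asked what happens beyond finite families. They also suggested that interim IR, more than the seller's knowledge, is the assumption to scrutinize. We remove both assumptions: the prior is arbitrary and IR holds ex post.

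### Previous results

- Ronen [R] introduced the lookahead auction, which earns half the optimal revenue.
- Ronen and Saberi [RS] introduced the oracle model and proved a barrier of $3/4$ for the restricted class of ascending auctions.
- Dobzinski, Fu and Kleinberg [DFK] implemented the $k$-lookahead auction in polynomial time for fixed $k$, with ratio $(2k-1)/(3k-1)$. They asked for the best ratio achievable in polynomial time.
- Chen, Hu, Lu and Wang [CHLW] improved the ratio to $e^{1-1/k}/(e^{1-1/k}+1)$, which tends to $e/(e+1)$.
- Dobzinski and Uziely [DU] showed that this limit is tight for the $k$-lookahead auction itself.

To our knowledge, no earlier result ruled out a polynomial-time approximation scheme for general randomized auctions. The NP-hardness result of [PP] concerns deterministic auctions and explicitly listed priors.

### Model

Bidder $i$ has a value in a known set $V_i\subset\mathbb R_{\ge0}$ of size at most $m$. The prior $D$ is a distribution on $V=\prod_iV_i$. An *auction algorithm* receives the bids, queries $D$ adaptively, and chooses payments and at most one winner.

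As in [DFK, DU], the algorithm must be dominant-strategy truthful and IR at every profile in $V$, in expectation over its own coins. This must hold for every $D$. We write $\mathrm{OPT}(D)$ for the largest expected revenue of any auction with these properties. Query bounds hold in expectation for each prior and bid profile.

We consider three oracles, in increasing order of strength.

- A **point query** returns $D(v)$.
- A **marginal query** specifies values for any subset of the bidders and returns their joint probability. Ratios of such answers give the conditional distributions of the oracle model in [DFK].
- A **linear query** specifies any $\phi:V\to\mathbb R$ and returns the real number $\mathbb E_D[\phi]$.

A sample from $D$ can be simulated with $nm$ marginal queries. A sample conditioned on any event can be simulated with $nm$ linear queries. So our lower bounds also cover sample access.

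### New results

**Theorem 1.** There is a constant $c>0$ such that, for every $\varepsilon>0$ and all large $n$, the following holds with $m=n$. An auction algorithm that earns at least $\left(\frac e{e+1}+\varepsilon\right)\mathrm{OPT}(D)$ for every $D$ needs

- (a) at least $n^{c\log n/\log\log n}$ queries if it uses marginal queries;
- (b) at least $n^{c\log\log n/\log\log\log n}$ queries if it uses linear queries.

**Theorem 2.** For every $\varepsilon\in(0,1)$ there is an auction algorithm that earns at least $(1-\varepsilon)\mathrm{OPT}(D)$ for every $D$. It uses $(nm)^{O_\varepsilon(\log nm)}$ point queries and arithmetic operations in expectation. Only the winner pays, and never more than her bid.

Theorem 1 needs no complexity assumption. Together with [CHLW], it shows that **the supremum of the ratios achievable in polynomial time is exactly $e/(e+1)$**. This answers the question of [DFK] for truthful-in-expectation auctions. Theorems 1(a) and 2 match up to a factor $\log\log n$ in the exponent. The corresponding question with a deterministic benchmark remains open.

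Interim IR behaves very differently. Say that $D$ satisfies the *Crémer–McLean condition* if, for each $i$, the matrix $(D(v_i,v_{-i}))$ has linearly independent rows.

**Proposition 3.** Fix $V$ and $\varepsilon\in(0,1)$. There is one dominant-strategy truthful auction that is interim IR and extracts the full surplus under every prior satisfying the Crémer–McLean condition. Its only access to the prior is a random number of samples, with mean at most $\varepsilon$.

This gives a positive answer to the infinite-family question of [FHHK] when the sample size may be random and payments may be unbounded. A fixed sample size cannot suffice [ACS].

Sections 3–5 prove Theorem 1. We construct a packing problem that cannot be approximated with few queries, and then embed it in an auction. Section 6 proves Theorem 2, and Section 7 proves Proposition 3.

## 2. Auctions as packings

A *ray* $\rho=(i,v_{-i},p)$, where $p\in V_i$, consists of the profiles $(v_i,v_{-i})$ with $v_i\ge p$. Its weight is $w_\rho=p\,D(\rho)$.

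In a truthful auction, each allocation probability $x_i(v)$ is nondecreasing in $v_i$. Let $y_\rho\ge0$ be the increment of $x_i(\cdot,v_{-i})$ at $p$, taking $x_i=0$ below the lowest value. IR at the lowest value and the downward incentive constraints bound bidder $i$'s payment by $\sum_{p\le v_i}p\,y_{(i,v_{-i},p)}$.

These payments are themselves truthful and IR, because they describe a lottery over posted prices. Write $\mathrm{Rev}_D(x)$ for the revenue they produce. Then

$$\mathrm{OPT}(D)=\max\Big\{\sum_\rho w_\rho y_\rho:\ y\ge0,\ \sum_{\rho\ni v}y_\rho\le1\text{ for all }v\in V\Big\}.\tag{1}$$

## 3. A hard packing problem

### 3.1 Construction

Let $M$ be a power of $2^{20}$ tending to infinity, and let $\mathbb F$ be the field of order $M$. Let $K=K(M)\to\infty$ satisfy $K^{2K+2}\le M^{1/20}$. Put

$$N=M^4,\qquad r=M^{1/20},\qquad \theta=K^{-2},\qquad d=K^{2K+2},\qquad g=rd\le M^{1/10}.$$

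*Points* are elements of $\mathbb F^N$, and *lines* are axis-parallel lines. A *root* is a point whose coordinates sum to zero. There are $Z=M^{N-1}$ roots and $NZ$ lines, and each line contains exactly one root.

**Step 1: geometry.** Independently, make each line a *candidate* with probability $g/N$ and give it a uniform colour in $[r]$. A *cell* is a pair (root, colour). Each line belongs to the cell given by its root and its colour.

Obtain $\mathcal L$ by deleting every candidate that

- lies on a cycle of at most $2K$ candidates in the point–line incidence graph, or
- contains a point lying on more than $2g$ candidates, or
- belongs to a cell with more than $2d$ candidates.

**Step 2: hidden marks.** Fix $K$ disjoint subsets of $\mathbb F$, each of size $M'=\lfloor M/K\rfloor$. A point has *type $k$* if its coordinate sum lies in the $k$th subset. Every line has $M'$ points of each type.

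Mark each typed point independently with probability $\alpha$, where $1-(1-\alpha)^{M'}=\theta$. Then $\theta\le M'\alpha\le2\theta$. Let $Y_k(\ell)$ indicate that the line $\ell$ has a marked point of type $k$. For each line, these $K$ bits are independent Bernoulli($\theta$) variables.

**Step 3: activity.** Define $f_K(0)=\theta$ and $f_K(1)=1$. For $k<K$ and $Y'=(Y_{k+1},\dots,Y_K)$, define

$$f_k(0,Y')=\theta f_{k+1}(Y'),\qquad f_k(1,Y')=(1-\theta)\big(1-f_{k+1}(Y')\big).$$

Let $f=f_1$, which takes values in $[0,1]$. Given the marks, make each candidate $\ell$ *active* independently with probability $f(Y(\ell))$. The instance is the set $X$ of active lines in $\mathcal L$.

We use two properties of $f$.

- **(F1)** $f(0,\dots,0)=\theta^K$ and $f(0,\dots,0,1)=\theta^{K-1}$.
- **(F2)** For $k<K$, the average of $f$ over $Y_k\sim\mathrm{Bernoulli}(\theta)$ does not depend on $Y_{k+1},\dots,Y_K$.

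For (F2), note that the average of $f_k$ over $Y_k$ is the constant $\theta(1-\theta)$. Once $Y_1,\dots,Y_{k-1}$ are fixed, $f$ is an affine function of $f_k$.

Informally, the useful lines are the active lines with no marks. By (F2), a mark of type $k+1$ can be recognized only through marks of type $k$ on the lines around it. Finding each of those takes a search among about $M$ points, and the searches nest $K$ deep.

**Lemma 4.**

- (a) Conditioned on being a candidate, a given line is deleted with probability $o(1)$.
- (b) With probability $1-o(1)$, every subcube of $\mathbb F^N$ contains at most $N^2$ roots at which the lines in all its free directions are candidates.

*Proof.* (a) By Chernoff bounds, the last two deletion rules apply with probability at most $Me^{-g/3}+e^{-d/3}$.

In a cycle of $s$ lines, every direction that occurs does so at least twice. So a given line lies on at most $(Ms)^sN^{s/2-1}$ such cycles. The other lines of a cycle are all candidates with probability $(g/N)^{s-1}$. The first rule therefore applies with probability at most $\sum_{s=2}^{2K}(sg/M)^s=o(1)$.

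(b) Distinct roots lie on disjoint sets of lines. For a subcube with $j\ge1$ free directions, the count is thus a sum of independent indicators with total mean at most $(Mg/N)^j\le1$. It reaches $N^2$ with probability at most $1/(N^2)!$. There are $(M+1)^N$ subcubes, and the case $j=0$ is trivial. ∎

### 3.2 A large packing exists

**Lemma 5.** There are weights $y^*_\ell\ge0$, supported on $X$, that sum to at most $1$ in each cell and to at most $r$ at each point, with $\mathbb E\sum_\ell y^*_\ell\ge(1-o(1))rZ$.

*Proof.* Call a line *good* if it is an active candidate with no marked point. Put $\mu=d\theta^K(1-\theta)^K=(1-o(1))K^2$ and $\xi=\mu^{-1/3}$. Each line is good with probability $r\mu/N$.

Condition on $\ell$ being good, and take $u\in\ell$. The lines through $u$ are disjoint apart from $u$. Hence the others are good independently, each with probability at most $r\mu/(N(1-\alpha))$. With probability $1-o(1)$, all of the following hold:

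- the cell of $\ell$ has at most $(1+\xi)\mu$ good lines;
- each point of $\ell$ lies on at most $(1+\xi)r\mu$ good lines;
- $\ell\in\mathcal L$.

The first two statements follow from Chernoff bounds. The third follows from Lemma 4(a), since the goodness of a candidate is independent of the rest of Step 1.

Give weight $1/((1+\xi)\mu)$ to each good line passing these three tests, and weight zero to all other lines. ∎

### 3.3 Stable rules find only small packings

Fix the outcome of Step 1. Call a random set $U\subseteq\mathcal L$ *sparse* if $|U|\le M^{K/4}$ always and $\Pr[\ell\in U]\le M^{-K/3}$ for each $\ell$. Call a function $F:2^{\mathcal L}\to[0,1]$ *stable* if

$$\mathbb E_U\,|F(X\triangle U)-F(X)|\le M^{-2}$$

for every fixed $X\subseteq\mathcal L$ and every sparse $U$.

**Lemma 6.** Let $\ell_0\in\mathcal L$, and let $u_0\in\ell_0$ have type $K$. Let $E_0$ be the event that $\ell_0$ is active and has no marked point. Let $E_1$ be the event that $\ell_0$ is active and $u_0$ is its only marked point. Every stable $F$ satisfies

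$$\big|\mathbb E[F(X)\mid E_0]-\mathbb E[F(X)\mid E_1]\big|\le3M^{-2}.$$

*Proof.* **The tree.** Grow a tree from $u_0$. The children of a point are the lines of $\mathcal L$ through it, other than the line by which it was reached ($\ell_0$ in the case of $u_0$). If a line's parent has type $k\ge2$, its children are its $M'$ points of type $k-1$. If its parent has type $1$, the line is a leaf.

Since $\mathcal L$ has no cycle of at most $2K$ lines, nothing occurs twice in the tree. For the same reason, the only tree points on a tree line are its parent and its children, and $u_0$ is the only tree point on $\ell_0$. No other line of $\mathcal L$ contains a tree point.

**The coupling.** We generate two worlds, where world $j$ has the law conditioned on $E_j$. First draw the marks of non-tree points and the activities of non-tree lines, identically in both worlds. Here $\ell_0$ is active and its points other than $u_0$ are unmarked. Mark $u_0$ in world 1 only.

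Then process the tree lines from the top down. For each line, draw its activity given the marks of its non-child points. Then draw its children's marks given those marks and the activity. Couple these draws as follows.

1. If the parent's mark agrees in the two worlds, use identical draws.
2. If it disagrees and the parent has type $k\ge2$, the activity has the same law in both worlds, by (F2) applied to $k-1$. Use the same activity, and draw the children's marks independently in the two worlds.
3. If it disagrees and the parent has type $1$, draw the two activities independently.

Let $X^0$ and $X^1$ be the resulting instances. They can differ only at leaves whose $K$ ancestor points all disagree.

In case 2, the law of the children's marks is a mixture of "none marked" and the prior conditioned on at least one mark. So in each world, each child is marked with probability at most $\gamma:=\alpha/\theta\le2/M'$. It follows that

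$$\mathbb E|X^0\triangle X^1|\le(2g)^K(2M'\gamma)^{K-1}\le(8g)^K.$$

By Markov's inequality, $|X^0\triangle X^1|\le M^{K/4}$ except with probability at most $M^{-2}$.

**A hybrid instance.** Each leaf has $K-1$ ancestor points other than $u_0$. Let $U_0$ consist of the leaves in $X^0\triangle X^1$ for which at least half of these ancestors are unmarked in world 0. Let $U_1$ be the rest of $X^0\triangle X^1$. For a leaf in $U_1$, at least half of these ancestors are unmarked in world 1. Also,

$$X^0\triangle U_0=X^1\triangle U_1.$$

At every step, the law of world 0's draw given the past of both worlds depends only on its own past. We may therefore generate all of world 0 first. We then generate world 1 from the top down, copying or redrawing with fresh coins.

Given world 0, a leaf can enter $U_0$ only if a fixed set of at least $(K-1)/2$ of its ancestors are each marked by a fresh draw. This has probability at most $\gamma^{(K-1)/2}\le M^{-K/3}$. By symmetry, the same bound holds for $U_1$ given world 1.

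Replace $U_j$ by the empty set whenever $|U_j|>M^{K/4}$. Now $U_j$ is sparse given world $j$, and the displayed identity fails with probability at most $M^{-2}$. Applying stability once in each world proves the lemma. ∎

Splitting the difference between the two worlds in this way is in the spirit of Aaronson's relational adversary method [A].

**Proposition 7.** For each $X\subseteq\mathcal L$, let $y(X)\in\mathbb R_{\ge0}^{\mathcal L}$ satisfy $\sum_{\ell\ni u}y_\ell(X)\le1$ at every point $u$. If each function $y_\ell/M$ is stable, then

$$\mathbb E\sum_{\ell\in X}y_\ell(X)\le\Big(\frac4K+\frac{6g}M\Big)Z=o(Z).$$

*Proof.* The total weight of the lines containing a marked point is at most the number of marked points. That number has expectation $KM'\alpha Z\le2Z/K$.

Fix $\ell\in\mathcal L$, and define $E_0$ and $E_1(u_0)$ as in Lemma 6. The $M'$ events $E_1(u_0)$ are disjoint and equally likely. By (F1),

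$$\sum_{u_0}\Pr[E_1(u_0)]=\frac{M'\alpha}{(1-\alpha)\theta}\Pr[E_0]\ge\Pr[E_0].$$

Lemma 6 then gives

$$\mathbb E[y_\ell\mathbf 1_{E_0}]\le\sum_{u_0}\mathbb E[y_\ell\mathbf 1_{E_1(u_0)}]+3/M.$$

Sum this over the at most $2gZ$ lines of $\mathcal L$. The active lines with no marks contribute at most $2Z/K+6gZ/M$. ∎

## 4. Embedding the packing in an auction

There will be one strong bidder and many weak bidders with values near $1$. A modular sum of the weak bids determines the strong bidder's equal-revenue distribution. This device is due to Dobzinski and Uziely [DU]. Our addition is that the packing instance determines which bidders are left out of the sum.

### 4.1 The strong bidder

Fix integers $J>A\ge1$. Put $\Lambda=J-A$ and $R=J/\Lambda$. Bidder $0$ has the possible values

$$t_k=1+\frac A{\Lambda+1-k},\qquad k\in[\Lambda],$$

so that $t_1=R$. For $h\in[J]$, let $\bar h=\min(h,\Lambda)$. Define a distribution $H_h$ by $\Pr[v_0\ge t_k]=R/t_k$ for $k\le\bar h$, and $\Pr[v_0\ge t_k]=0$ for $k>\bar h$.

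If $h$ is uniform and $v_0\sim H_h$, then

$$\Pr[v_0\ge t_k]=\frac{J+1-k}J\cdot\frac R{t_k}=\frac{\Lambda+1-k}\Lambda.$$

So $v_0$ is uniform on its $\Lambda$ values. Define

$$\psi(k,h)=H_h(\{t_k\})-R\,\mathbf 1[k=\bar h].$$

Since $\Pr[\bar h=k]\ge1/J$, we have

$$\mathbb E_h\,\psi(k,h)\le0,\qquad -R\le\psi\le1.\tag{2}$$

Moreover,

$$P:=\Pr[v_0<t_{\bar h}]=\sum_{k<\Lambda}\frac1\Lambda\Big(1-\frac1{t_k}\Big)=\frac A\Lambda\sum_{s=A+2}^J\frac1s.$$

As $J\to\infty$ with $A/J\to1/e$, we get $P/R\to1/e$. Fix $A$ and $J$, depending only on $\varepsilon$, so that

$$\frac R{R+P}<\frac e{e+1}+\frac\varepsilon2.\tag{3}$$

### 4.2 The prior

There is a weak bidder $a=(i,j)$ for each $i\in[N]$ and $j\in\mathbb F$. Her values are distinct numbers in $[1-1/M,1]$. They are indexed, in increasing lexicographic order, by triples

$$(b_a,z_a,c_a)\in[M^6]\times\mathbb F\times\mathbb Z_J.$$

Fix a map $\chi:\mathbb F\to[r]$ with fibres of equal size. For $z=(z_a)$, define a point $\pi(z)$ and a colour $\kappa(z)$ by

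$$\pi(z)_i=\sum_jz_{ij},\qquad\kappa(z)=\chi\Big(\sum_{i,j}j\,z_{ij}\Big).$$

Call $z$ *balanced* if $\sum_az_a=0$, that is, if $\pi(z)$ is a root. The linear map $z\mapsto(\pi(z),\sum j\,z_{ij})$ is surjective. So a uniform balanced $z$ has a uniform cell $(\pi(z),\kappa(z))$.

Let $X\subseteq\mathcal L$. Bidder $(i,j)$ is *silent* at a balanced $z$ if the line through $\pi(z)$ in direction $i$ lies in $X$ and has colour $\kappa(z)$. Define

$$h(z,c)=\sum_{a\text{ not silent at }z}c_a\pmod J,$$

viewed as an element of $[J]$.

The prior $D_X$ draws $b$, $c$ and a balanced $z$ uniformly and independently, and then draws $v_0\sim H_{h(z,c)}$. At most $2d<N$ directions contain silent bidders, so $h$ is uniform given $z$.

**Lemma 8.** If $y^*\ge0$ is supported on $X$ and satisfies the cell and point constraints of Lemma 5, then

$$\mathrm{OPT}(D_X)\ge R+\Big(1-\frac1M\Big)P\,\frac{\sum_\ell y^*_\ell}{rZ}.$$

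*Proof.* We describe an auction. If $z$ is balanced, offer the strong bidder the price $t_{\bar h(z,c)}$. Otherwise make her no offer.

For $a=(i,j)$, let $z^a$ be the unique balanced vector that agrees with $z$ outside coordinate $a$. Let $\ell$ be the line through $\pi(z)$ in direction $i$. Allocate to $a$ with probability $y^*_\ell/M$ if $a$ is silent at $z^a$ and $v_0<t_{\bar h(z^a,c)}$. Otherwise do not allocate to her. She pays $1-1/M$ if she wins.

Neither $z^a$ nor $\ell$ depends on her bid. When she is silent at $z^a$, neither does $h(z^a,c)$. So her outcome does not depend on her bid, and the auction is truthful and IR.

It remains to check feasibility.

- Suppose $z$ is balanced. Then every $z^a$ equals $z$, and weak bidders are served only when the strong bidder declines. Their total allocation is the sum of $y^*$ over one cell, which is at most $1$.
- Suppose $\sum_az_a=\tau\ne0$. Passing from $z$ to $z^{(i,j)}$ subtracts $\tau j$ from the argument of $\chi$. For each $i$, exactly $M/r$ values of $j$ therefore give the colour of the line in direction $i$. The total allocation is at most $\sum_{\ell\ni\pi(z)}y^*_\ell/r\le1$.

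The strong bidder pays $R$ in expectation. Given $z$, she declines with probability $P$. The cell of $z$ is uniform among the $rZ$ cells, which gives the stated revenue. ∎

We now go in the other direction. Let $x$ be any monotone feasible allocation rule. Let $\underline x_a$ be $x_a$ evaluated after replacing $(z_a,c_a)$ by the lowest pair and keeping $b_a$. For a line $\ell$ in direction $i$, define

$$y_\ell=\sum_{j\in\mathbb F}\mathbb E\,\underline x_{(i,j)}(t_k;b,z,c),\tag{4}$$

where $k$, $b$, $c$ and $z\in\pi^{-1}(\ell)$ are uniform and independent.

**Lemma 9.** These weights satisfy $\sum_{\ell\ni u}y_\ell\le1$ at every point $u$, and

$$\mathrm{Rev}_{D_X}(x)\le R+\frac\Lambda Z\sum_{\ell\in X}y_\ell+O(1/M).$$

*Proof.* The function $\underline x_{(i,j)}$ ignores $z_{ij}$, and changing $z_{ij}$ moves $\pi(z)$ along $\ell$. So (4) is unchanged if $z$ is uniform on $\pi^{-1}(u)$, for any one point $u\in\ell$. The first claim now follows from $\sum_a\underline x_a\le\sum_ax_a\le1$.

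Given the weak bids $\omega=(b,z,c)$, the strong bidder's expected payment is

$$R\,x_0(t_{\bar h};\omega)\le R\Big(1-\sum_ax_a(t_{\bar h};\omega)\Big).$$

Each weak bidder pays at most her allocation probability. Hence

$$\mathrm{Rev}_{D_X}(x)\le R+\sum_k\sum_a\mathbb E_\omega\big[\psi(k,h)\,x_a(t_k;\omega)\big].$$

By monotonicity, $x_a$ lies between $\underline x_a$ at $b_a$ and $\underline x_a$ at $b_a+1$. Read the latter as $1$ when $b_a=M^6$. Averaging over $b_a$ and telescoping gives $\mathbb E[x_a-\underline x_a]\le M^{-6}$. There are $M^5$ weak bidders, so replacing every $x_a$ by $\underline x_a$ costs $O(1/M)$.

Now fix $z$. If $a$ is not silent, averaging over $c_a$ makes $h$ uniform and leaves $\underline x_a$ unchanged. By (2), her term is nonpositive.

For silent bidders, use $\psi\le1$. Their lines lie in $X$, and $\pi(z)$ is a uniform root. So their terms total at most $\frac\Lambda Z\sum_{\ell\in X}y_\ell$. ∎

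## 5. Proof of Theorem 1

Given $n$, take the largest power $M$ of $2^{20}$ with $M^8\le n$. For large $n$, the construction has at most $n$ bidders and at most $n$ values per bidder. Pad it with bidders of value zero.

For part (a), take $K$ maximal subject to $d\le M^{1/20}$. For part (b), take $K$ maximal subject to $2^{2d}\le M$. These choices give, respectively,

$$K=\Theta\Big(\frac{\log n}{\log\log n}\Big)\qquad\text{and}\qquad K=\Theta\Big(\frac{\log\log n}{\log\log\log n}\Big).$$

We always have $\sum y^*_\ell\le rZ$. By Lemmas 4 and 5, we can therefore fix an outcome of Step 1 that satisfies Lemma 4(b) and has conditional expectation $\mathbb E\sum y^*_\ell\ge(1-o(1))rZ$. Lemma 8 gives

$$\mathbb E\,\mathrm{OPT}(D_X)\ge R+P-o(1).\tag{5}$$

Consider an auction algorithm that makes at most $M^{K/30}$ queries in expectation. Stopping it after $Q=\lceil M^{K/30+3}\rceil$ queries changes any outcome probability by at most $M^{-3}$. We will show that its average revenue is at most $R+o(1)$. By (3) and (5), it then fails the guarantee on some prior, which proves the theorem.

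### (a) Marginal queries

Let $x^X$ be the algorithm's allocation rule under $D_X$, and define $y(X)$ from it by (4). Then $y_\ell(X)/M$ is the probability that a randomly designated bidder wins at a random bid profile. The law of this bidder and profile does not depend on $X$.

Fix a marginal query. Let $I$ be the set of directions $i$ for which some bidder $(i,j)$ is unspecified. The query confines $\pi(z)$ to a subcube with free directions $I$.

Write the answer as a sum over balanced $z$. Suppose that some line through $\pi(z)$ with direction in $I$ is not in $\mathcal L$. Then some unspecified bidder is not silent, whatever $X$ is. Her $c_a$ makes $h$ uniform, so the term for $z$ does not depend on $X$.

By Lemma 4(b), the remaining terms involve at most $N^2$ roots. The answer thus depends only on whether each of at most $2gN^2\le M^9$ lines lies in $X$, and the query determines these lines.

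For sparse $U$, the stopped runs on $D_X$ and $D_{X\triangle U}$ with the same coins differ with probability at most $QM^9M^{-K/3}\le M^{-3}$. Hence $y_\ell/M$ is stable. Proposition 7 and Lemma 9 bound the average revenue by $R+o(1)$.

### (b) Linear queries

We mask the exact answers by perturbing the prior. The calculation is the standard one for adaptive sensing in Gaussian noise [ACD].

Conditioned on a cell, $D_X$ depends only on the set $T$ of that cell's lines that lie in $X$. Write $D_\iota$ for this conditional distribution, where $\iota=(\text{cell},T)$. There are at most $2^{2d}\le M$ indices $\iota$ per cell. We have

$$D_X\ \propto\ \sum_\iota W(X)_\iota D_\iota,$$

where $W(X)$ is a 0/1 vector with a single $1$ in each cell.

Let $G$ be a standard Gaussian vector, let $\sigma=M^{-6}$, and put

$$\widetilde W=W(X)+M^{-2}\mathbf 1+\sigma G,\qquad\widetilde D\ \propto\ \sum_\iota\widetilde W_\iota D_\iota.$$

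The event $\mathcal G=\{\|G\|_\infty\le N\}$ fails with probability at most $2rZMe^{-N^2/2}\le M^{-3}$. On $\mathcal G$, every entry of $\widetilde W-W(X)$ lies in $[0,2M^{-2}]$. Then $\widetilde D$ is a prior within total variation distance $2/M$ of $D_X$.

All values are at most $A+1$. So replacing $D_X$ by $\widetilde D$ changes $\mathrm{OPT}$, and the revenue of any fixed allocation rule, by $O(1/M)$. Our hard priors are the $\widetilde D$, conditioned on $\mathcal G$, and (5) holds for them too.

Let $x^X$ be the algorithm's allocation rule under $\widetilde D$, averaged over $G$ given $\mathcal G$. It is monotone and feasible. Define $y(X)$ from it by (4). As before, it suffices to prove that $y_\ell/M$ is stable.

Each query answer is a ratio of two linear functions of $\widetilde W$, always with the same denominator. Thus $y_\ell(X)/M$ is within $2M^{-3}$ of the acceptance probability of a fixed procedure that makes at most $Q+1$ adaptive linear measurements of $W(X)+\sigma G$. Here $G$ is unconditioned, and any undefined behaviour counts as rejection.

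By Gram–Schmidt, we may assume that the measurement vectors $q_1,q_2,\dots$ are orthonormal. Given the past, the $s$th answer is then normal with mean $\langle q_s,W(X)\rangle$ and variance $\sigma^2$.

Let $U$ be sparse, and put $\delta=W(X\triangle U)-W(X)$. This vector has entries in $\{0,\pm1\}$, of which at most $2M^{K/4}$ are nonzero. Each entry is nonzero with probability at most $2dM^{-K/3}$. By Cauchy–Schwarz, every unit vector $q$ satisfies

$$\mathbb E_U\langle q,\delta\rangle^2\le2M^{K/4}\sum_\iota q_\iota^2\Pr[\delta_\iota\ne0]\le4dM^{-K/12}.$$

By the chain rule, the relative entropy of the transcript under $X$ with respect to the transcript under $X\triangle U$ is

$$\sum_s\frac{\mathbb E\langle q_s,\delta\rangle^2}{2\sigma^2}.$$

The expectation here is under $X$, so the law of $q_s$ does not depend on $U$. The average over $U$ is therefore at most $2d(Q+1)M^{12-K/12}\le M^{-6}$.

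By the inequalities of Pinsker and Jensen, the two acceptance probabilities differ by at most $M^{-3}$ on average. The total error is at most $5M^{-3}$, so $y_\ell/M$ is stable. This completes the proof of Theorem 1. ∎

## 6. Proof of Theorem 2

We define a near-optimal solution of the exponentially large program (1), and then sample exactly from its restriction to the submitted bids. The iteration is a variant of known parallel methods for positive linear programs [LN, AO]. We choose its update rule so that each round costs only a constant factor to simulate. Notation from Sections 3–5 is not carried over.

### 6.1 The iteration

Discard the rays of weight zero and the profiles that lie in no remaining ray. At such profiles the item is not sold.

Let $\Delta=\max(nm,2)$. Each profile lies in at most $\Delta$ rays, and each ray has at most $\Delta$ profiles. Put $W_v=\max_{\rho\ni v}w_\rho$. Since $y\equiv1/\Delta$ is feasible,

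$$\sum_vW_v\le\Delta\sum_\rho w_\rho\le\Delta^2\,\mathrm{OPT}.$$

Set

$$\delta=\frac\varepsilon9,\qquad\beta=\Big\lceil\frac1\delta\ln\frac{\Delta^2}\delta\Big\rceil,\qquad\eta=\frac1{4\beta},\qquad T=\Big\lceil\frac{2\ln(4\Delta)}{\eta\delta^2}\Big\rceil=O_\varepsilon(\log^2\Delta).$$

For a vector $y$, define

$$L_v=\sum_{\rho\ni v}y_\rho,\qquad\lambda_v=W_vL_v^\beta,\qquad\lambda(\rho)=\sum_{v\in\rho}\lambda_v,\qquad g_\rho=\frac{w_\rho-\lambda(\rho)}{w_\rho+\lambda(\rho)}\in[-1,1].$$

Start from $y^0\equiv1/(2\Delta)$, and update by

$$y^{t+1}_\rho=y^t_\rho(1+\eta g^t_\rho).$$

A bar denotes an average over $t=0,\dots,T-1$.

**Lemma 10.** We always have $L_v^t\le1+\eta$. Moreover, $w\cdot\bar y\ge(1-7\delta)\mathrm{OPT}$.

*Proof.* If $L_v\ge1$, then $\lambda_v\ge W_v$, so no ray through $v$ increases. Otherwise $L_v$ grows by a factor of at most $1+\eta$. This proves the first claim.

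Define

$$a=w\cdot y,\qquad b=\sum_\rho y_\rho\lambda(\rho)=\sum_v\lambda_vL_v,\qquad\Gamma=\sum_\rho y_\rho\big(w_\rho+\lambda(\rho)\big)g_\rho^2.$$

**Step 1: $\bar a$ is nearly at least $\bar b$.** Consider the potential

$$\Phi(y)=w\cdot y-\sum_v\frac{W_vL_v^{\beta+1}}{\beta+1}.$$

Its first-order change in one update is $\eta\Gamma$. By Cauchy–Schwarz, the squared change in $L_v$ is at most $\eta^2L_v\sum_{\rho\ni v}y_\rho g_\rho^2$. The Taylor remainder therefore has size at most

$$\tfrac12\beta\eta^2(1+\eta)^\beta\,\Gamma\le\eta\Gamma/2.$$

So each update increases $\Phi$ by at least $\eta\Gamma/2$. Since $\Phi(y^0)\ge-\mathrm{OPT}$ and $\Phi(y^T)\le2\,\mathrm{OPT}$, we get $\bar\Gamma\le3\delta^2\mathrm{OPT}$.

The inequality $\lambda-w\le\delta(w+\lambda)+\frac{(w-\lambda)^2}{4\delta(w+\lambda)}$ gives $b-a\le\delta(a+b)+\Gamma/(4\delta)$. Hence

$$(1+\delta)\bar a\ge(1-\delta)\bar b-\delta\,\mathrm{OPT}.\tag{6}$$

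**Step 2: $\bar b$ is nearly at least $\mathrm{OPT}$.** We have $y^T_\rho/y^0_\rho\le4\Delta$ and $\ln(1+\eta g)\ge\eta g-\eta^2$. Therefore

$$\bar g_\rho\le\frac{\ln(4\Delta)}{\eta T}+\eta\le\delta.$$

Since $\frac{1-s}{1+s}\ge\frac{1-s}2$ for $s\ge0$, it follows that $\bar\lambda(\rho)\ge(1-2\delta)w_\rho$. Weak duality for (1) gives $\sum_v\bar\lambda_v\ge(1-2\delta)\mathrm{OPT}$.

At any time, the profiles with $L_v<1-\delta$ contribute at most $(1-\delta)^\beta\sum_vW_v\le\delta\,\mathrm{OPT}$ to $\sum_v\lambda_v$. The other profiles contribute at most $b/(1-\delta)$. Thus

$$\bar b\ge(1-\delta)(1-3\delta)\mathrm{OPT}.$$

Substituting into (6) proves the lemma. ∎

So $\hat y=(1-2\delta)\bar y$ is feasible for (1) and has value at least $(1-\varepsilon)\mathrm{OPT}$.

### 6.2 Exact sampling

We construct two procedures recursively. Every call uses fresh randomness.

- $\mathrm{Ray}_t(v)$ returns each $\rho\ni v$ with probability $y^t_\rho/L^t_v$.
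- $\mathrm{Point}_t(\rho)$ returns $\bot$ or a profile $v\in\rho$, with probabilities proportional to $w_\rho$ and $\lambda^t_v$ respectively.

At $t=0$, both can be computed directly with $\mathrm{poly}(\Delta)$ point queries.

Given the procedures at time $t$, define two coins.

- $\mathrm{Coin}_t(\rho)$ shows heads immediately with probability $\frac{1-\eta}{1+\eta}$. Otherwise it shows heads exactly when $\mathrm{Point}_t(\rho)=\bot$.
- $\mathrm{Coin}_t(v)$ also shows heads immediately with probability $\frac{1-\eta}{1+\eta}$. Otherwise it draws $\rho=\mathrm{Ray}_t(v)$ and shows heads exactly when $\mathrm{Point}_t(\rho)=\bot$.

The symbol $\bot$ has probability $(1+g^t_\rho)/2$. So the two heads probabilities are

$$\frac{y^{t+1}_\rho}{(1+\eta)y^t_\rho}\qquad\text{and}\qquad\frac{L^{t+1}_v}{(1+\eta)L^t_v}.\tag{7}$$

We obtain the procedures at time $t+1$ by rejection sampling.

- For $\mathrm{Ray}_{t+1}(v)$, draw $\rho=\mathrm{Ray}_t(v)$. Accept it if $\mathrm{Coin}_t(\rho)$ shows heads.
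- For $\mathrm{Point}_{t+1}(\rho)$, draw from $\mathrm{Point}_t(\rho)$. Accept $\bot$ with probability $(1+\eta)^{-\beta}$. Accept a profile $v$ if $\beta$ independent flips of $\mathrm{Coin}_t(v)$ all show heads.

By (7), both procedures have exactly the required laws.

Each trial succeeds with probability at least $(1-2\eta)^\beta\ge1/2$. In expectation, a trial makes at most $1+4\eta\beta=2$ calls to procedures at time $t$. The worst-case expected cost $C_t$ therefore satisfies $C_{t+1}\le4C_t+O(\beta)$. This gives

$$C_T\le4^T\,\mathrm{poly}(\Delta,1/\varepsilon)=\Delta^{O_\varepsilon(\log\Delta)}.$$

Finally, we use a linear Bernoulli factory. Bernoulli factories were introduced to mechanism design in [DHKN]. We need the following theorem of Huber [H]: given $C>1$, $\delta\in(0,1)$ and a coin of unknown bias $p$ with $Cp\le1-\delta$, one can simulate a coin of bias exactly $Cp$ using $O(C/\delta)$ flips in expectation. For $C\le1$ the simulation is trivial.

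**The auction.** On bids $v$:

1. Choose $t$ uniformly from $\{0,\dots,T-1\}$.
2. Flip a coin of bias $(1-2\delta)L^t_v$. On tails, keep the item.
3. On heads, draw $(i,v_{-i},p)=\mathrm{Ray}_t(v)$ and sell to bidder $i$ at price $p$.

To implement step 2, take the conjunction of a coin of known bias $L^0_v$ with $\mathrm{Coin}_0(v),\dots,\mathrm{Coin}_{t-1}(v)$. By (7), its bias is $L^t_v/(1+\eta)^t$. Apply the factory with $C=(1-2\delta)(1+\eta)^t\le\Delta^{O_\varepsilon(1)}$. Its promise holds because $(1-2\delta)(1+\eta)\le1-\delta$.

Every ray $\rho\ni v$ is selected with probability exactly $\hat y_\rho$, and $\hat y$ does not depend on the bids. By Section 2, the auction is truthful and earns $w\cdot\hat y\ge(1-\varepsilon)\mathrm{OPT}$. Its expected cost is $\Delta^{O_\varepsilon(\log\Delta)}$. ∎

## 7. Proof of Proposition 3

As in [FHHK], run a second-price auction and add side payments that do not depend on the payer's own bid. This preserves truthfulness.

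Fix bidder $i$. Let $A$ be the matrix $(D(v_i,v_{-i}))$. Let $s(v_i)=\sum_{v_{-i}}D(v)u_i(v)$, where $u_i$ is her second-price utility. It suffices to charge an integrable payment whose mean $L(v_{-i})$ satisfies $AL=s$, since her interim utility is then zero. One solution is

$$L=\frac{A^\top\operatorname{adj}(AA^\top)\,s}{\omega},\qquad\omega=\det(AA^\top)>0.$$

The numerator entries and $\omega$ are fixed homogeneous polynomials of degree $2|V_i|$ in $D$. Replace each monomial by the indicator of a corresponding sequence of samples. This gives bounded unbiased estimators that use at most $2m$ samples.

Let $\hat\omega_1,\hat\omega_2,\dots$ be independent estimators of $\omega$, with $|\hat\omega_j|\le B$ for a constant $B$ depending only on $V$. We use the standard device of evaluating a random term of a series. Draw $k\ge0$ with probability $2^{-k-1}$, and form

$$\frac{2^{k+1}}B\prod_{j=1}^k\Big(1-\frac{\hat\omega_j}B\Big).$$

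This variable is nonnegative, and its mean is $B^{-1}\sum_{k\ge0}(1-\omega/B)^k=1/\omega$. Multiply it by an independent estimator of the numerator entry at $v_{-i}$. The product is an integrable payment with mean $L(v_{-i})$.

Doing this for all bidders uses at most $4nm$ samples in expectation. To reach mean $\varepsilon$, compute the side payments only with probability $\varepsilon/(4nm)$, and scale them by the reciprocal of that probability. ∎
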